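\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\loc}{{\rm loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\Large\bf Zero diffusion-dispersion limit of the modified Korteweg--de Vries--Burgers equation with Riemann initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} The equation $u_t+(u^3)_x=\ep u_{xx}+\alpha\ep^2u_{xxx}$, $\alpha>0$, is the standard model for undercompressive shock waves. We prove that for all Riemann initial data its solution converges, as $\ep\to0$, to the Riemann solution which Jacobs, McKinney and Shearer built from travelling waves. No smallness is assumed and the data are not smoothed. For general data, we prove that every jump of every limit is admissible in their sense. In particular, every undercompressive shock of the limit obeys the kinetic relation. The proof turns the limit into a large-time problem by scaling, and then uses an exact balance law for the exponential of the potential of $u$.

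\section{Introduction}

This paper concerns the limit $\ep\to0$ in the modified Korteweg--de Vries--Burgers equation
\begin{equation}\label{eq}
u_t+(u^3)_x=\ep u_{xx}+\alpha\ep^2u_{xxx}
\end{equation}
with Riemann initial data
\begin{equation}\label{data}
u(0,x)=s(x):=\begin{cases}u_l,&x<0,\\ u_r,&x>0.\end{cases}
\end{equation}
Here $\ep>0$ is the diffusion coefficient, and the constant $\alpha>0$ fixes the ratio of dispersion to diffusion. The formal limit is the conservation law
\begin{equation}\label{cl}
u_t+(u^3)_x=0.
\end{equation}

When the flux is not convex and dispersion balances diffusion, the limit need not be Kruzhkov's entropy solution. It may contain undercompressive shocks, which characteristics enter on one side and leave on the other. These shocks have to be selected by an extra condition, the \emph{kinetic relation}, which is found from the travelling waves of the regularized equation. The theory of nonclassical shocks \cite{L} rests on the expectation that this condition describes the actual limit of time-dependent solutions. Equation \eqref{eq} is the basic case in which to test it.

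Jacobs--McKinney--Shearer \cite{JMS} classified the travelling waves of \eqref{eq} and used them to solve the Riemann problem for \eqref{cl}. Hayes--LeFloch \cite{HL} formulated the selection as a kinetic relation, and Amadori--Baiti--LeFloch--Piccoli \cite{ABLP} constructed solutions obeying it by front tracking. See \cite{EHS} for a survey with numerical evidence.

As for the limit itself, Schonbek \cite{S} obtained strongly convergent subsequences by compensated compactness. If the dispersion coefficient is $o(\ep^2)$, the limit is Kruzhkov's solution; see \cite{LN,KL}. In the balanced regime of \eqref{eq}, the limits are weak solutions satisfying the entropy inequality for $u^2$ \cite{HL}. One such inequality determines the solution for a strictly convex flux \cite{P,DOW}, but for the cubic flux it allows a continuum of Riemann solutions. Stability of a single undercompressive profile under small perturbations was studied by Howard--Zumbrun \cite{HZ} and Dodd \cite{D}. The recent stability theorems for composite waves, such as \cite{KVW} and, with dispersion, \cite{HK}, treat weak Lax shocks and small perturbations. To our knowledge, it has remained open whether the solutions of \eqref{eq}--\eqref{data} converge to the solution of \cite{JMS}, and whether limits of \eqref{eq} obey the kinetic relation at all.

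In this paper both questions are answered affirmatively. The starting point is the idea used by Huang--Jiang--Wang \cite{HJW} for the compressible Navier--Stokes equations. If the regularized equation is solved with the discontinuous Riemann data themselves, then all the solutions are rescalings of a single one. A local theory for rough data carries this solution through the initial layer, and the singular limit becomes a question about its large-time behavior.

In \cite{HJW} that question is settled by a stability estimate for weak waves. This is not possible here, because an undercompressive shock of \eqref{eq} is never weak, and a step is a large perturbation of its profile. We use instead the following identity. Take $\ep=1$ and $\alpha=\frac12$, and let $\Psi$ be the potential with $\Psi_x=u$. For every $k$ between $u_r$ and $u_l>u_r$,
\begin{equation}\label{key}
\frac{d}{dt}\int e^{2(\Psi-kx+k^3t)}dx=-6\Big(k+\frac23\Big)\int (u-k)^2e^{2(\Psi-kx+k^3t)}dx .
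\end{equation}
The exponential is suggested by the Cole--Hopf transformation \cite{H}. The cubic term cancels against the dispersion as it does in Miura's transformation \cite{Mi}. A local form of \eqref{key} shows that the limit potential satisfies the inequalities of viscosity solutions \cite{CEL}, but with a sign that changes at a critical slope. This change of sign is the kinetic relation. We also use the test function of De Lellis--Otto--Westdickenberg \cite{DOW} and a Sturm-type argument as in Matano \cite{Ma}.

We now recall the waves of \cite{JMS}. Put
\begin{equation}\label{A}
A=\frac13\sqrt{\frac2\alpha},\qquad \sigma(a,b)=a^2+ab+b^2 .
\end{equation}
A jump of \eqref{cl} with left state $u_-$ and right state $u_+$ has speed $\sigma(u_-,u_+)$. For $u_->u_+$ we call it \emph{admissible} in the following two cases.

$\bullet$ Classical shock:
\begin{equation}\label{C}
u_+\ge\max\{-u_-/2,\,-A\}.
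\end{equation}

$\bullet$ Undercompressive shock obeying the kinetic relation:
\begin{equation}\label{U}
u_->2A,\qquad u_+=A-u_- .
\end{equation}
For $u_-<u_+$ the jump is admissible if $(-u_-,-u_+)$ is. Apart from borderline cases, these are the jumps that have a travelling wave profile \cite{JMS}.

The Riemann solution $\bar u(x/t)$ is defined as follows. If $u_l>2A$ and $u_r<-A$, it consists of the undercompressive shock from $u_l$ to
$$u_m=A-u_l,$$
followed by the classical wave from $u_m$ to $u_r$. That wave is a rarefaction if $u_r<u_m$ and a shock if $u_r>u_m$. If $u_l<-2A$ and $u_r>A$, we use the symmetry $u\mapsto-u$. In all other cases $\bar u$ is Kruzhkov's solution.

Our main result is the following.

\begin{theorem}\label{main}
Let $\alpha>0$, let $u_l,u_r\in\R$ be arbitrary, and let $1\le p<4$. For every $\ep>0$, the problem \eqref{eq}--\eqref{data} has a unique global solution with $u^\ep-s\in C([0,\infty);H^{1/3}(\R))$, and it is smooth for $t>0$.
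\begin{itemize}
\item For every $t>0$ and $L>0$,
\begin{equation}\label{limit}
\lim_{\ep\to0}\int_{-L}^{L}|u^\ep(t,x)-\bar u(x/t)|^p\,dx=0 .
\end{equation}
\item More generally, let $U$ solve \eqref{eq} with $\ep=1$ and $U(0,\cdot)-s\in H^{1/3}(\R)$, of any size. Then $U$ is global and
\begin{equation}\label{asym}
\lim_{\tau\to\infty}\int_{-L}^{L}|U(\tau,\tau\xi)-\bar u(\xi)|^p\,d\xi=0 .
\end{equation}
\end{itemize}
\end{theorem}

For general data we need a definition. A function $u$ has a \emph{jump} $(u_-,u_+)$ at $(t_0,x_0)$, $t_0>0$, if two conditions hold. First, $u$ is bounded near this point. Second, as $r\to0$, $u(t_0+rt,x_0+rx)$ converges in $L^1_\loc(\R^2)$ to a function equal to $u_-$ on the left of a line $x=ct$ and to $u_+\ne u_-$ on its right.

\begin{theorem}\label{general}
Let $u^\ep$ solve \eqref{eq} with data $u_0^\ep$ such that $u_0^\ep\to u_0$ in $L^2_\loc$ and
\begin{equation}\label{hyp}
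\sup_\ep\int\Big(|u_0^\ep-s|^2+|u_0^\ep-s|^4+\ep^2|\partial_xu_0^\ep|^2\Big)dx<\infty .
\end{equation}
Every sequence $\ep\to0$ has a subsequence along which $u^\ep$ converges in $L^p_\loc([0,\infty)\times\R)$, $p<6$, to a weak solution $u$ of \eqref{cl}. For every such limit:
\begin{itemize}
\item Every jump of $u$ is admissible.
\item If $u_0$ is bounded and either $\inf u_0>-A$ or $\sup u_0<A$, then $u$ is Kruzhkov's solution, and the whole family converges.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The compactness in Theorem \ref{general} is essentially that of \cite{S,HL}; what is new is the description of the limit. The threshold $A$ in the last assertion is sharp, by Theorem \ref{main}. We obtain no rate of convergence. We also do not prove that the limit is unique for general, non-Riemann data that reach both $A$ and $-A$.
\end{remark}

\noindent{\bf Notations.} For $k\in\R$ and a smooth function $\varphi(t,x)$ we write
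$$\zeta_k(t,x)=kx-k^3t,\qquad \Res[\varphi]=\varphi_t+\varphi_x^3 ,$$
and we abbreviate $\zeta_{u_l}$ to $\zeta_l$. We say that $\varphi$ \emph{touches} a continuous function $W$ \emph{from above} (\emph{below}) at $P$ if $W-\varphi$ has a local maximum (minimum) at $P$. The number $\varphi_x(P)$ is the \emph{slope}. Bounds on measurable functions hold almost everywhere. Constants $C$, $C_T$ do not depend on $\ep$.

\section{Wave profiles}

The substitution $u\mapsto cu(c^2t,x)$, $c=\sqrt{2\alpha}$, changes $(\ep,\alpha,A)$ into $(c^2\ep,\frac12,\frac23)$. So from now on
$$\alpha=\tfrac12,\qquad A=\tfrac23 .$$
Following \cite{HJW}, introduce
\begin{equation}\label{scaling}
\tau=\frac t\ep,\qquad y=\frac x\ep,\qquad u^\ep(t,x)=U(\tau,y).
\end{equation}
Then $U$ solves
\begin{equation}\label{eq1}
U_\tau+(U^3)_y=U_{yy}+\tfrac12U_{yyy}.
\end{equation}
The data \eqref{data} and the solution $\bar u(x/t)$ are unchanged by \eqref{scaling}. Hence \eqref{limit} is the case $U(0,\cdot)=s$ of \eqref{asym}.

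In this section we describe the waves in $\bar u$ through their potentials. We shall use the identities
\begin{equation}\label{alg}
\zeta_a-\zeta_b=(a-b)\big(x-\sigma(a,b)t\big),\qquad \sigma(a,k)-\sigma(a,b)=(k-b)(k+a+b).
\end{equation}

\subsection{Undercompressive shock wave}

Let $u_l>2A$ and $u_m=A-u_l<-A$. By \eqref{alg}, the shock from $u_l$ to $u_m$ has speed
\begin{equation}\label{speed}
\sigma_*:=\sigma(u_l,u_m)=\sigma(u_l,-A).
\end{equation}
Thus the chord of $u^3$ between $u_m$ and $u_l$ meets the graph a third time at $-A$, whatever $u_l$ is. The profile of the shock is $U=\frac13-a\tanh a(y-\sigma_*\tau)$ with $a=u_l-\frac13$ \cite{JMS}, but we shall not need it.

\subsection{Classical waves}

For bounded $u_0$, the equation $\Res[\Psi]=0$ has a Lipschitz viscosity solution $\Psi^{cl}$ with $\Psi^{cl}(0,x)=\int_0^xu_0$. This means that $\Res[\varphi]\le0$ wherever $\varphi$ touches $\Psi^{cl}$ from above, and $\Res[\varphi]\ge0$ wherever it touches from below. The derivative $\Psi^{cl}_x$ is Kruzhkov's solution of \eqref{cl}, and it takes values in $[\inf u_0,\sup u_0]$; see \cite{CEL,KR}.

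We need the usual comparison principle, with the observation that only certain slopes matter.

\begin{lemma}\label{comp}
Let $\Psi^*$ be a Lipschitz viscosity solution for $t>t_1$, with $\Psi^*_x\in[k_1,k_2]$. Let $D$ be $(t_1,T)\times\R$ or $\{t_1<t<T,\ x>ct\}$, and let $W\in C(\overline D)$. Assume that
\begin{enumerate}
\item[(1)] $W\le\Psi^*$ on $\partial D\cap\{t<T\}$, and $W-\Psi^*\le o(|x|)$ as $|x|\to\infty$, uniformly in $t$;
\item[(2)] $\Res[\varphi]\le0$ at each point of $D$ where $\varphi$ touches $W$ from above with a slope in a fixed neighborhood of $[k_1,k_2]$.
\end{enumerate}
Then $W\le\Psi^*$ in $\overline D$. The same holds with the inequalities reversed and ``below'' in place of ``above''.
\end{lemma}

\begin{proof}
Otherwise $W-\Psi^*-\gamma/(T-t)$ is positive somewhere, for some $\gamma>0$. For small $\beta>0$, the function
$$W(t,x)-\Psi^*(t',x')-\frac{|t-t'|^2+|x-x'|^2}{2\nu}-\beta\sqrt{1+x^2}-\frac{\gamma}{T-t}$$
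attains a positive maximum. As $\nu\to0$, the two maximum points approach each other and stay in a compact subset of $D$, by (1). Put $k=(x-x')/\nu$ and $\theta=(t-t')/\nu$. Then $k\in[k_1,k_2]$, and
$$\theta+k^3\ge0,\qquad \theta+\gamma(T-t)^{-2}+(k+O(\beta))^3\le0 .$$
So $\gamma(T-t_1)^{-2}\le C\beta$, which is false for small $\beta$.
\end{proof}

\subsection{Superposition of an undercompressive shock and a classical wave}

Let $u_l>2A$ and $u_r\le-A$, and let $\Psi^{mr}$ be the viscosity solution for the Riemann data $(u_m,u_r)$. By \eqref{alg},
$$\sigma(u_m,k)-\sigma_*=(k-u_l)(k+A)\ge0\qquad\text{for }k\le-A .$$
Taking $k=u_r$ for a shock and $k=u_m$ for a rarefaction, we see that the wave in $\Psi^{mr}$ lies in $x\ge\sigma_*t$. Hence $\Psi^{mr}=\zeta_{u_m}=\zeta_l$ on the line $x=\sigma_*t$, and the potential of $\bar u$ is
\begin{equation}\label{pot}
\bar\Psi=\begin{cases}\zeta_l,&x\le\sigma_*t,\\ \Psi^{mr},&x\ge\sigma_*t.\end{cases}
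\end{equation}
This formula includes the case $u_r=-A$, where $\bar u$ is a single classical shock of speed $\sigma_*$.

\section{Proof of the main result}

\subsection{Reformulation of the problem}

For a solution $u^\ep$ of \eqref{eq}, define $\Psi^\ep$ by
\begin{equation}\label{Psi}
\Psi^\ep_x=u^\ep,\qquad \Psi^\ep_t=-(u^\ep)^3+\ep u^\ep_x+\tfrac12\ep^2u^\ep_{xx},\qquad \Psi^\ep(0,0)=0 .
\end{equation}
For $k\in\R$ and $v=u-k$, the entropy $v^2$ of \eqref{cl} has the flux
\begin{equation}\label{q}
q(u;k)=v^2\big(3k^2+4kv+\tfrac32v^2\big)\ge0 .
\end{equation}
Both theorems follow from the next two propositions.

\begin{proposition}\label{P1}
Under the assumptions of Theorem \ref{general}, along a subsequence of any sequence $\ep\to0$, we have $u^\ep\to u$ in $L^p_\loc$ for $p<6$, and $\Psi^\ep\to\Psi$ locally uniformly on $[0,\infty)\times\R$. The limit has the following properties.
\begin{itemize}
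\item[(i)] $\Psi_x=u\in L^6_\loc$, $\Psi_t=-u^3$ and $\Psi(0,x)=\int_0^xu_0$. Moreover,
\begin{gather}
\Big|\Psi(t,x)-\int_0^xs\Big|\le C_T(1+|x|)^{1/2}\qquad(t\le T),\label{growth}\\
\partial_t(u-k)^2+\partial_xq(u;k)\le0\qquad\text{for all }k\in\R.\label{ent}
\end{gather}
\item[(ii)] Let $\varphi$ touch $\Psi$ with slope $k$ at a point $P$ with $t>0$. Then at $P$,
\begin{align}
(k+A)\Res[\varphi]&\le0\quad\text{if it touches from above},\label{above}\\
(A-k)\Res[\varphi]&\ge0\quad\text{if it touches from below}.\label{below}
\end{align}
\item[(iii)] If $\varphi$ touches from above, $u\le m$ near $P$ and $k<-m$, then $\Res[\varphi](P)\le0$. If it touches from below, $u\ge-m$ near $P$ and $k>m$, then $\Res[\varphi](P)\ge0$.
\item[(iv)] If $u\in C((0,\infty);L^2_\loc)$, then $u^\ep(t,\cdot)\to u(t,\cdot)$ in $L^p_\loc$ for every $t>0$ and $p<4$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{P2}
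Let $\Psi$ be continuous and let $(u,\Psi)$ satisfy (i)--(iii).
\begin{itemize}
\item[(a)] Every jump of $u$ is admissible.
\item[(b)] If $u_0$ is bounded, and $\inf u_0>-A$ or $\sup u_0<A$, then $\Psi=\Psi^{cl}$.
\item[(c)] If $u_0=s$, then $u(t,x)=\bar u(x/t)$.
\end{itemize}
\end{proposition}

Granted these and global existence, Theorem \ref{general} is immediate. For Theorem \ref{main}, let $U$ be as in \eqref{asym}. We skip the initial layer by considering the solutions
$$\tilde u^\ep(t,x)=U(1+t/\ep,\,x/\ep)$$
of \eqref{eq}. For their data the integral in \eqref{hyp} is $O(\ep)$, so $u_0=s$. By (c), every subsequential limit is $\bar u(x/t)$. By (iv), $U(1+1/\ep,x/\ep)\to\bar u(x)$ in $L^p_\loc$. With $\tau=1+1/\ep$ we have $\ep\tau\to1$, and \eqref{asym} follows.

Global existence comes from the two statements below. Let $\tilde s$ be a smooth function equal to $s$ for $|y|\ge1$. Note that $s-\tilde s\in H^{1/3}$.

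\begin{proposition}[Local existence]\label{P3}
If $U(0)-\tilde s\in H^{1/3}$, then \eqref{eq1} has a unique solution with $U-\tilde s\in C([0,\tau_0];H^{1/3})$, where $\tau_0>0$ depends only on the norm of the data. For $\tau>0$, $U-\tilde s$ is smooth with values in every $H^n$. If $U(0)-\tilde s\in H^1$, the solution is continuous in $H^1$ up to $\tau=0$.
\end{proposition}

\begin{proof}
The function $V=U-\tilde s$ solves
$$V_\tau=LV-\big((\tilde s+V)^3-\tilde s^3\big)_y+g,\qquad L=\partial_y^2+\tfrac12\partial_y^3,\quad g\in C_c^\infty .$$
By Plancherel's theorem, $\|\partial_ye^{\tau L}\|_{H^r\to H^{r+\theta}}\le C\tau^{-(1+\theta)/2}$ for $\tau\le1$, $\theta\ge0$. Since $H^{1/3}\subset L^2\cap L^6$, the map $V\mapsto(\tilde s+V)^3-\tilde s^3$ is Lipschitz on bounded sets from $H^{1/3}$ to $L^2$. So Duhamel's formula defines a contraction. The same formula gives $V(\tau)\in H^r$ for all $r<1$ and $\tau>0$. As $H^r$ is an algebra for $r>\frac12$, iteration gives the remaining claims.
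\end{proof}

\begin{proposition}[A priori estimate]\label{P4}
There is $\ep_0>0$ such that, for $\ep\le\ep_0$, every solution of \eqref{eq} with $u-\tilde s\in C([0,T];H^1)$ satisfies
\begin{equation}\label{apriori}
\begin{split}
&\sup_{t\le T}\int\big(|u-s|^2+|u-s|^4+\ep^2u_x^2\big)dx\\
&\qquad+\int_0^T\!\!\int\big(\ep u_x^2+\ep^3u_{xx}^2+e^{-|x|}u^6\big)dx\,dt\le C_T .
\end{split}
\end{equation}
The constant depends only on $T$, $u_l$, $u_r$ and the integral in \eqref{hyp}.
\end{proposition}

A local solution lies in $\tilde s+H^1$ at positive times. Rescaling it to $\ep=\ep_0$ and using \eqref{apriori}, we bound its $H^1$ norm on bounded time intervals. So it is global. It remains to prove Propositions \ref{P4}, \ref{P1} and \ref{P2}.

\subsection{Energy estimates}

\begin{proof}[Proof of Proposition \ref{P4}]
Let $k$ be a constant and $v=u-k$. Multiplying \eqref{eq} by $2v$ gives
\begin{equation}\label{E1}
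(v^2)_t+\big(q(u;k)+\tfrac32\ep^2u_x^2\big)_x=-2\ep u_x^2+\ep(v^2)_{xx}+\tfrac12\ep^2(v^2)_{xxx}.
\end{equation}
Next put $g=u^3-k^3$, $G=g-\frac12\ep^2u_{xx}$ and
$$e=\tfrac14(u^4-k^4)-k^3v+\tfrac14\ep^2u_x^2=v^2\big(\tfrac32k^2+kv+\tfrac14v^2\big)+\tfrac14\ep^2u_x^2 .$$
Then $e\ge\frac1{12}v^4+\frac14\ep^2u_x^2$. Since $u_t=-G_x+\ep u_{xx}$ and $e_t=Gu_t+\frac12\ep^2(u_xu_t)_x$, we have
\begin{equation}\label{E2}
e_t+H_x=-3\ep u^2u_x^2-\tfrac12\ep^3u_{xx}^2,\qquad H=\tfrac12G^2-\ep gu_x-\tfrac12\ep^2u_xu_t .
\end{equation}

The main parts of both fluxes are nonnegative, so we use a decreasing weight, as in Kato's smoothing estimate \cite{K}. Let $\omega=(1+e^x)^{-1}$, so that $|\omega''|,|\omega'''|\le|\omega'|\le\omega$. Put
$$\mathcal D=\ep(1+u^2)u_x^2+\ep^3u_{xx}^2 .$$
In $H$, substitute \eqref{eq} for $u_t$ and integrate the term $u_xu_{xxx}$ by parts once. Young's inequality then gives
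\begin{equation}\label{H}
\Big|\int\omega'\big(H-\tfrac12g^2\big)dx\Big|\le\int|\omega'|\big(\tfrac14g^2+C\ep\mathcal D\big)dx .
\end{equation}

Take $k=u_l$, and integrate the sum of \eqref{E1} and \eqref{E2} against $\omega$. For small $\ep$, the last term of \eqref{H} is absorbed by the dissipation, and
$$\frac d{dt}\int\omega(v^2+e)+\frac14\int\omega\mathcal D+\frac14\int|\omega'|g^2\le C\int\omega v^2 .$$
Gronwall's inequality bounds $\sup_t\int\omega(v^2+e)$, $\iint\omega\mathcal D$ and $\iint|\omega'|u^6$. Now take $k=u_r$ and the weight $1-\omega$. This gives
$$\frac d{dt}\int(1-\omega)(v^2+e)+\frac14\int(1-\omega)\mathcal D\le C\int|\omega'|\big(1+u^6+\mathcal D\big).$$
The time integral of the right side has just been bounded. Together, the two estimates give \eqref{apriori}.
\end{proof}

\begin{lemma}\label{compact}
The convergence in Proposition \ref{P1} holds, as do (i) and (iv).
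\end{lemma}

\begin{proof}
We follow \cite{S,T}. Let $\eta'\in C_c^\infty$ and $Q'=3u^2\eta'$. Then, for $u=u^\ep$,
$$\eta(u)_t+Q(u)_x=\big(\ep\eta'u_x+\tfrac12\ep^2\eta'u_{xx}\big)_x-\ep\eta''u_x^2-\tfrac12\ep^2\eta''u_xu_{xx}.$$
By \eqref{apriori}, the first term on the right tends to zero in $H^{-1}_\loc$, and the others are bounded in $L^1_\loc$. The left side is bounded in $W^{-1,\infty}$, so it is precompact in $H^{-1}_\loc$ by Murat's lemma \cite{Mu}.

Let $\nu_{t,x}$ be the Young measure of a subsequence. Apply the div-curl lemma \cite{T} to the entropies with $\eta'=\chi$ and $\eta'=3u^2\chi$, where $0\le\chi\in C_c^\infty$. For almost every $(t,x)$ it gives
$$\iint\Big\{\int_a^b\chi\,dz\int_a^b9z^4\chi\,dz-\Big(\int_a^b3z^2\chi\,dz\Big)^2\Big\}\,d\nu_{t,x}(a)\,d\nu_{t,x}(b)=0 .$$
By the Cauchy--Schwarz inequality the integrand is nonnegative. It is positive when $a\ne b$ and $\chi>0$ between $a$ and $b$. Taking a sequence of functions $\chi$ whose positivity intervals exhaust $\R$, we see that $\nu_{t,x}$ is a Dirac mass. With the $L^6_\loc$ bound, this gives convergence in $L^p_\loc$ for $p<6$.

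By \eqref{apriori}, $\Psi^\ep_x$ is bounded in $L^\infty_\loc(L^2_\loc)$ and $\Psi_t^\ep$ is bounded in $L^2_\loc$. Averaging in $x$ over intervals of length $r$, we get locally
$$|\Psi^\ep(t,x)-\Psi^\ep(t',x)|\le Cr^{1/2}+C|t-t'|^{1/2}r^{-1/2}.$$
So $\Psi^\ep$ is equicontinuous, and a subsequence converges locally uniformly. Passing to the limit in \eqref{Psi} and \eqref{E1} gives the equations in (i) and \eqref{ent}. The bound on $\int|u^\ep-s|^2dx$ gives \eqref{growth}.

To prove (iv), let $0\le\chi\in C_c^\infty(\R)$. From \eqref{E1} with $k=0$, H\"older's inequality and \eqref{apriori},
$$\int\chi\,u^\ep(t)^2dx\le\int\chi\,u^\ep(t')^2dx+C(t-t')^{1/3}+C\ep\qquad(t'<t).$$
Average over $t'\in(t-\delta,t)$, let $\ep\to0$, and then let $\delta\to0$. This gives $\limsup\int\chi u^\ep(t)^2\le\int\chi u(t)^2$. Also $u^\ep(t)\rightharpoonup u(t)$, because $\Psi^\ep\to\Psi$ locally uniformly. So $u^\ep(t)\to u(t)$ in $L^2_\loc$, and the $L^4$ bound in \eqref{apriori} completes the proof.
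\end{proof}

\subsection{Weighted estimates}

We now prove (ii) and (iii). The equation is invariant under $u\mapsto-u$, so it suffices to treat functions that touch from above. The first lemma is the local form of \eqref{key}.

\begin{lemma}\label{ident}
Let $\varphi(t,x)$ be smooth, and put
$$k=\varphi_x,\qquad v=u^\ep-k,\qquad \rho=\exp\big(2(\Psi^\ep-\varphi)/\ep\big).$$
Then
\begin{equation}\label{id}
\tfrac12\ep\rho_t-\ep(\rho J)_x=-\rho\big\{\Res[\varphi]+3(k+A)v^2-\ep K\big\},
\end{equation}
where $J=\frac12\ep v_x-\frac12v^2+v-\frac32k^2$ and $K=(3k+1)k_x+\frac12\ep k_{xx}$.
\end{lemma}

\begin{proof}
By \eqref{Psi},
$$\tfrac12\ep\rho_t=\rho\big\{-\Res[\varphi]-3k^2v-3kv^2-v^3+\ep v_x+\tfrac12\ep^2v_{xx}+\ep k_x+\tfrac12\ep^2k_{xx}\big\}.$$
Since $\ep\rho_x=2v\rho$, we have
\begin{align*}
\rho\big(\tfrac12\ep^2v_{xx}-v^3\big)&=\tfrac12\ep\big(\rho(\ep v_x-v^2)\big)_x,\\
\ep\rho v_x&=\ep(\rho v)_x-2\rho v^2,\\
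-3k^2v\rho&=-\tfrac32\ep(k^2\rho)_x+3\ep kk_x\rho .
\end{align*}
Substitute these, and note that $3k+2=3(k+A)$.
\end{proof}

\begin{lemma}\label{touch}
Assertion (ii) of Proposition \ref{P1} holds.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $\Psi$ from above at $P$. Adding to $\varphi$ a constant and the squared distance to $P$, we may assume that $\Psi-\varphi$ has the strict local maximum $0$ at $P$.

Suppose that $(k+A)\Res[\varphi]>0$ at $P$. Choose a small closed ball $B$ about $P$ on which $k+A$ and $\Res[\varphi]$ have the same strict sign, and on which $\Psi-\varphi<0$ except at $P$. For small $\ep$, the expression in braces in \eqref{id} then has a fixed sign on $B$, and its modulus is at least some $\gamma>0$. Take $0\le\chi\in C_c^\infty(B)$ with $\chi=1$ near $P$. Integrating \eqref{id} against $\chi$ gives
\begin{equation}\label{lap}
\gamma\iint\chi\rho\le\ep\iint\rho\big(|\chi_t|+|\chi_x||J|\big).
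\end{equation}

There is $\delta>0$ such that $\Psi-\varphi\le-3\delta$ on the support of $\nabla\chi$. There is also a ball $B'$ about $P$ on which $\chi=1$ and $\Psi-\varphi\ge-\delta$. For small $\ep$ we have $|\Psi^\ep-\Psi|\le\delta/2$ on $B$, and $J$ is bounded in $L^1(B)$ by \eqref{apriori}. So \eqref{lap} yields
$$\gamma|B'|\,e^{-3\delta/\ep}\le Ce^{-5\delta/\ep},$$
which is false for small $\ep$.
\end{proof}

The next argument adapts that of \cite{DOW} to the cubic flux.

\begin{lemma}\label{dow}
Assertion (iii) of Proposition \ref{P1} holds.
\end{lemma}

\begin{proof}
Again let $\Psi-\varphi$ have the strict local maximum $0$ at $P$. Now $k=\varphi_x(P)$ is a constant, and $v=u-k$. Suppose that $\gamma:=\Res[\varphi](P)>0$.

For small $\delta>0$, let $F=(\Psi-\varphi+\delta)_+$ near $P$, extended by zero. Its support shrinks to $P$ as $\delta\to0$. We have $F_t\in L^2$, $F_x\in L^6$, $v^2\in L^3_\loc$ and $q(u;k)\in L^{3/2}_\loc$. So, after mollification, $F$ can be used as a test function in \eqref{ent}:
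$$\iint\big(F_tv^2+F_xq(u;k)\big)\ge0 .$$
On $\{F>0\}$ we have $F_t=-(u^3-k^3)-\gamma+o(1)$ and $F_x=v+o(1)$, where $o(1)$ is uniform as $\delta\to0$. By \eqref{q},
$$v\,q(u;k)-(u^3-k^3)v^2=\tfrac12(u+k)v^4\le\tfrac12(m+k)v^4 .$$
Since $m+k<0$ and $q\le C(v^2+v^4)$, the integrand is at most $-c(v^2+v^4)$ on $\{F>0\}$, for small $\delta$ and some $c>0$. Hence $v=0$ on this nonempty open set, and so $F_t=-\gamma+o(1)<0$ there. This contradicts $\iint F_t=0$.
\end{proof}

Lemmas \ref{compact}, \ref{touch} and \ref{dow} prove Proposition \ref{P1}.

\subsection{Identification of the limit}

It remains to prove Proposition \ref{P2}. Properties (i)--(iii) are invariant under $(u,\Psi)\mapsto(-u,-\Psi)$. The growth condition in Lemma \ref{comp} will always follow from \eqref{growth}.

\begin{proof}[Proof of (a)]
By symmetry, let $u_->u_+$. Near the jump $\Psi$ is Lipschitz. Its blow-ups therefore converge locally uniformly to $\min\{\zeta_{u_-},\zeta_{u_+}\}$. Both \eqref{ent} and \eqref{above} pass to this limit. For \eqref{above}, make the maximum strict and use the nearby maxima of the blow-ups.

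For a single jump, \eqref{ent} reads $(u_--u_+)^3(u_-+u_+)\ge0$. In particular $u_->0$. For $u_+<k<u_-$, let $\varphi$ be the convex combination of $\zeta_{u_-}$ and $\zeta_{u_+}$ with slope $k$. It touches the limit from above at the origin, and
$$\Res[\varphi]=-(u_--k)(k-u_+)(k+u_-+u_+).$$
So \eqref{above} gives
\begin{equation}\label{sign}
(k+A)(k+u_-+u_+)\ge0\qquad\text{for all }k\in(u_+,u_-).
\end{equation}
If $u_+\ge-A$, let $k\downarrow u_+$ to get $u_+\ge-u_-/2$. This is \eqref{C}. If $u_+<-A$, the first factor in \eqref{sign} changes sign inside the interval. The second factor must vanish at the same point, so $u_-+u_+=A$. This is \eqref{U}.
\end{proof}

We say that a function $\theta$ on $\R$ has a \emph{valley} if $\theta(y_2)<\min\{\theta(y_1),\theta(y_3)\}$ for some $y_1<y_2<y_3$.

\begin{lemma}\label{sturm}
Let $|k|<A$, $k\notin\{u_l,u_r\}$, and $\Theta=\Psi-\zeta_k$. If $\Theta(0,\cdot)$ has no valley, then $\Theta(t_0,\cdot)$ has no valley for any $t_0>0$.
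\end{lemma}

\begin{proof}
Fix $\ell\in\R$ and work in the strip $[0,t_0]\times\R$. We claim that every component $\mathcal C$ of $\{\Theta>\ell\}$ meets the line $t=0$. By \eqref{growth}, $|\Theta|\to\infty$ as $|x|\to\infty$, uniformly in $t$. So an unbounded component contains a half-strip, and the claim holds for it.

Suppose that $\mathcal C$ is bounded and does not meet $t=0$. For small $\gamma>0$, the function $\Theta-\gamma/(t_0-t)$ attains its maximum over $\overline{\mathcal C}$ at a point of $\mathcal C$ with $0<t<t_0$. There $\varphi=\zeta_k+\gamma/(t_0-t)$ touches $\Psi$ from above with $\Res[\varphi]>0$, contrary to \eqref{above}. This proves the claim. In the same way, by \eqref{below}, every component of $\{\Theta<\ell\}$ meets $t=0$.

Now let $y_1<y_2<y_3$ form a valley at time $t_0$. Choose $\ell$ with $\Theta(t_0,y_2)<\ell<\min\{\Theta(t_0,y_1),\Theta(t_0,y_3)\}$. Join the three points to the line $t=0$ by paths in their components. The middle path is disjoint from the other two, so the endpoints come in the same order. They form a valley of $\Theta(0,\cdot)$.
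\end{proof}

\begin{proof}[Proof of (b)]
By symmetry, let $\inf u_0>-A$. Choose $k_0\in(-A,0)$ with $k_0<\inf u_0$. By Lemma \ref{sturm}, $(\Psi-\zeta_{k_0})(t,\cdot)$ has no valley. It tends to $+\infty$ as $x\to+\infty$, so it is nondecreasing. That is, $u\ge k_0$.

If $\varphi$ touches $\Psi$ from below, then $\Res[\varphi]\ge0$. This follows from \eqref{below} for slopes $k<A$, and from (iii) with $m=|k_0|$ for $k\ge A$. If $\varphi$ touches from above with slope $k>-A$, then $\Res[\varphi]\le0$ by \eqref{above}. Since $\Psi^{cl}_x\ge\inf u_0>-A$, Lemma \ref{comp} gives both $\Psi\ge\Psi^{cl}$ and $\Psi\le\Psi^{cl}$.
\end{proof}

\begin{proof}[Proof of (c)]
By (b) and symmetry, we may assume that
$$u_l\ge A,\qquad u_r\le-A .$$
Then $\Psi(0,x)=\min\{u_lx,u_rx\}$. By Lemma \ref{comp} and \eqref{above}, $\Psi\le\zeta_k$ for $-A<k\le u_l$. By continuity,
\begin{equation}\label{upper}
\Psi\le\zeta_k\qquad\text{for }-A\le k\le u_l .
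\end{equation}

\emph{Step 1: the solution to the left of the shock.} By \eqref{growth}, $M(t)=\max_x\Psi(t,x)$ exists and is continuous. Lemma \ref{comp} with constant $\Psi^*$ shows that $M$ is nonincreasing. By Lemma \ref{sturm} with $k=0$, $\Psi(t,\cdot)$ is nondecreasing up to any of its maximum points and nonincreasing after it. Fix $t_0>0$ and put
$$W(t,x)=\min\Big\{\max_{y\le x}\Psi(t,y),\ M(t_0)\Big\},\qquad 0\le t\le t_0 .$$

Let $\varphi$ touch $W$ from below at a point with $0<t<t_0$. If $W=M(t_0)$ there, then $\varphi$ has a local maximum, and $\Res[\varphi]=0$. If $W<M(t_0)\le M(t)$ there, then $W=\Psi$ and $u\ge0$ nearby. In that case $\Res[\varphi]\ge0$, by \eqref{below} and by (iii) with $m=0$.

The function $\min\{\zeta_l,M(t_0)\}$ is the viscosity solution describing the shock from $u_l$ to $0$, and it equals $W$ at $t=0$. So $W\ge\min\{\zeta_l,M(t_0)\}$ by Lemma \ref{comp}. The reverse inequality follows from \eqref{upper}. Evaluate at $t=t_0$ and define the continuous function
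$$h(t)=\frac{M(t)+u_l^3t}{u_l},\qquad h(0)=0 .$$
Since $t_0$ is arbitrary, we obtain
\begin{equation}\label{struct}
\Psi=\zeta_l\ \text{ for }x\le h(t),\qquad \Psi<\zeta_l\ \text{ and }\ u\le0\ \text{ for }x>h(t).
\end{equation}

Three consequences follow.

First, $\Res[\varphi]\ge0$ whenever $\varphi$ touches $\Psi$ from below. For slopes less than $A$ this is \eqref{below}. A positive slope can occur only where $x<h(t)$, and there $\Psi=\zeta_l$. Hence, by Lemma \ref{comp},
\begin{equation}\label{lower}
\Psi\ge\Psi^{cl}.
\end{equation}

Second, by (iii) with $m=0$,
\begin{equation}\label{right}
\Res[\varphi]\le0\quad\text{if $\varphi$ touches from above in $\{x>h(t)\}$ with negative slope.}
\end{equation}

Third, put $\sigma_0=\frac34u_l^2=\min_k\sigma(u_l,k)$. Since $u\le u_l$,
$$(\partial_t+\sigma_0\partial_x)(\Psi-\zeta_l)=(u_l-u)(u+\tfrac12u_l)^2\ge0 .$$
So the nonpositive function $\Psi-\zeta_l$ is nondecreasing along lines of speed $\sigma_0$. By \eqref{struct},
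\begin{equation}\label{hspeed}
h(t_0)\ge h(t)+\sigma_0(t_0-t)\qquad(0\le t\le t_0).
\end{equation}

\emph{Step 2: the case $u_l\le2A$.} In view of \eqref{lower} and Lemma \ref{comp}, it suffices to show that $\Res[\varphi]\le0$ whenever $\varphi$ touches $\Psi$ from above. By \eqref{above}, \eqref{struct} and \eqref{right}, only a slope $k\le-A$ at a point $P$ on $x=h(t)$ has to be considered.

Define $c$ by $\varphi_t(P)=-u_l^3-c(k-u_l)$. By \eqref{upper}, $\zeta_l$ also touches $\Psi$ from above at $P$, and so does every convex combination of $\varphi$ and $\zeta_l$. For the combination with slope $k'\in[k,u_l]$, the value of $\Res$ at $P$ is
$$(k'-u_l)\big(\sigma(u_l,k')-c\big).$$
So \eqref{above} gives $c\le\sigma(u_l,k')$ for $-A<k'<u_l$. Since $-u_l/2\ge-A$, it follows that $c\le\sigma_0\le\sigma(u_l,k)$. Hence $\Res[\varphi](P)\le0$, and $\Psi=\Psi^{cl}$.

\emph{Step 3: for $u_l>2A$, the shock speed is $\sigma_*$.} Put $\Theta=\Psi-\zeta_{-A}$. By \eqref{upper}, $\Theta\le0$. By \eqref{struct}, \eqref{alg} and \eqref{speed},
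\begin{equation}\label{Theta}
\Theta=(u_l+A)(x-\sigma_*t)\qquad\text{for }x\le h(t).
\end{equation}
Hence $h(t)\le\sigma_*t$. If $u_r=-A$, then $\Psi^{cl}$ is a single shock of speed $\sigma_*$, and \eqref{lower} gives $h(t)=\sigma_*t$.

Now let $u_r<-A$. We first claim that
\begin{equation}\label{max}
\max_x\Theta(t,x)=0\qquad\text{for all }t>0 .
\end{equation}
For $u_r<k<-A$, let $N_k(t)=\max_x(\Psi-\zeta_k)$. It is continuous, and $N_k(0)=0$. Suppose that $N_k(t_0)<0$. For small $\gamma>0$, the function $\Psi-\zeta_k-\gamma/t$ attains its maximum over $(0,t_0]\times\R$ at a time $t<t_0$. There $\varphi=\zeta_k+\gamma/t$ touches $\Psi$ from above, with $\Res[\varphi]<0$ and $k+A<0$. This contradicts \eqref{above}. So $N_k\ge0$. As $k\uparrow-A$, the maximum points stay bounded by \eqref{growth}, and \eqref{max} follows.

Suppose that $h(t_0)<\sigma_*t_0$ for some $t_0$. By \eqref{max} and \eqref{Theta}, $\Theta(t_0,x_1)=0$ at some $x_1>h(t_0)$. Put
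$$r=\tfrac12(x_1-h(t_0)),\qquad X(t)=x_1-3A^2(t_0-t),$$
and let $S=\{0\le t\le t_0,\ |x-X(t)|\le r\}$. Since $\sigma_0>3A^2$, \eqref{hspeed} gives $X(t)-h(t)\ge2r$. So $S\subset\{x>h(t)\}$, and $x\ge r$ on the bottom of $S$. On $S$ consider
$$\varphi=\zeta_{-A}+\delta\Big(\frac{(x-X(t))^2}{r^2}-1\Big)+\Lambda\delta^2t .$$
Its slope is $-A+\xi$, where $\xi=2\delta(x-X)/r^2$, and
$$\Res[\varphi]=\Lambda\delta^2-3A\xi^2+\xi^3 .$$
Take $\Lambda=1+16A/r^2$. For small $\delta>0$, the slope is negative and $\Res[\varphi]>0$ on $S$.

On the sides of $S$ we have $\Psi\le\varphi$, because $\Theta\le0$. On the bottom, $\Theta\le(u_r+A)r\le-\delta$ for small $\delta$, so again $\Psi\le\varphi$. By \eqref{right}, for $\gamma>0$ the function $\Psi-\varphi-\gamma/(t_0-t)$ has no interior maximum in $S$. Letting $\gamma\to0$, we get $\Psi\le\varphi$ on $S$. Thus
$$0=\Theta(t_0,x_1)\le-\delta+\Lambda\delta^2t_0,$$
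which is false for small $\delta$. Therefore $h(t)=\sigma_*t$.

\emph{Step 4: the solution to the right of the shock.} Let $u_l>2A$ and $D=\{0<t<T,\ x>\sigma_*t\}$. By Step 3, \eqref{struct} and Section 2.3, $\Psi=\Psi^{mr}$ on the bottom and on the side of $D$. The slopes of $\Psi^{mr}$ lie in $(-\infty,-A]$. For test functions with negative slope, $\Psi$ satisfies both viscosity inequalities in $D$, by \eqref{below} and \eqref{right}. So Lemma \ref{comp} gives $\Psi=\Psi^{mr}$ in $D$. Together with \eqref{struct}, this shows that $\Psi$ is the function $\bar\Psi$ of \eqref{pot}, that is, $u(t,x)=\bar u(x/t)$.
\end{proof}

This completes the proof of Proposition \ref{P2}, and with it the proofs of Theorems \ref{main} and \ref{general}.

\end{document}
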